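\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{questions}[theorem]{Questions}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\Dax}{Dax}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fq}{fq}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\inte}{int}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mN}{\mathcal N}
\newcommand{\mS}{\mathcal S}
\newcommand{\step}[1]{\vskip 6pt\noindent\emph{Step #1}:}

\begin{document}

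\title{Concordance, Isotopy and Self-Referential Discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in an oriented topological 4-manifold with good fundamental group, concordant 2-spheres with immersed dual spheres are isotopic. The duals need not be embedded, framed or common to the two spheres. Thus the Freedman--Quinn--Stong classification of $\pi_1$-negligible spheres up to concordance is a classification up to isotopy. More generally, concordant $\pi_1$-negligible surfaces of any genus differ only by self-referential discs. Two $\pi_1$-negligible discs are isotopic if and only if they are joined by a concordance with vanishing Dax invariant.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The 4-dimensional light bulb theorems \cite{Ga1}, \cite{ST}, \cite{Ga2}, \cite{KT} decide when homotopic spheres or discs are isotopic, provided that the two surfaces share a dual sphere which is embedded and has trivial normal bundle. The surfaces produced by Freedman's embedding theorems come with much less. Such a surface is \emph{$\pi_1$-negligible}, i.e.\ removing it does not change the fundamental group. Equivalently, it meets some \emph{immersed} sphere once and transversely. Freedman and Quinn \cite[10.5]{FQ} and Stong \cite{St} classified $\pi_1$-negligible spheres up to concordance. This paper shows that, topologically and for good fundamental groups, theirs is also the classification up to isotopy. For surfaces in general, the whole gap between concordance and isotopy is accounted for by Gabai's self-referential discs.

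To see the difficulty, take $S=\CP^1$ in $M=(S^1\times B^3)\#\CP^2$. Every sphere dual to $S$ has odd self-intersection number, so no light bulb theorem applies. If $S'$ is $\pi_1$-negligible and concordant to $S$, then surgery methods lead at best to a homeomorphism of $M$, pseudo-isotopic to the identity, that takes $S$ to $S'$. In a simply connected manifold one would finish with the Perron--Quinn theorem that pseudo-isotopy implies isotopy. That statement is false for $S^1\times B^3$ \cite{BG}. Nevertheless $S'$ is isotopic to $S$.

Throughout, $M$ is an oriented topological 4-manifold, and surfaces are compact, connected, oriented and locally flat. A group is \emph{good} in the sense of Freedman and Quinn, so that the disc embedding theorem holds for it. Finite groups, solvable groups and groups of subexponential growth are good \cite{FQ}, \cite{FT}, \cite{KQ}.

\begin{theorem}\label{main}
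Let $\pi_1(M)$ be good. Two $\pi_1$-negligible 2-spheres in $M$ are isotopic if and only if they are concordant. The same holds for closed $\pi_1$-negligible surfaces of any genus whose fundamental groups map trivially to $\pi_1(M)$.
\end{theorem}

A sphere $S$ is \emph{s-characteristic} if $S\cdot G\equiv G\cdot G$ mod 2 for all $G\in\pi_2(M)$. A sphere with a framed immersed dual is not s-characteristic.

\begin{corollary}\label{classification}
Let $\pi_1(M)$ be good and let $S_0,S_1$ be homotopic $\pi_1$-negligible spheres in $M$.

i) If $S_0$ is not s-characteristic, then $S_0$ and $S_1$ are isotopic if and only if the Freedman--Quinn invariant $\fq(S_0,S_1)$ vanishes. In particular they are isotopic if $\pi_1(M)$ has no 2-torsion.

ii) If $S_0$ is s-characteristic and $\pi_1(M)$ has no 2-torsion, then they are isotopic if and only if their Stong invariant, which lies in a quotient of $H_1(M;\BZ/2)$, vanishes.
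\end{corollary}

So for good groups without 2-torsion, the sphere given by the sphere embedding theorem with framed duals \cite[Theorem B]{PRT} is unique up to isotopy among the $\pi_1$-negligible spheres in its homotopy class.

\begin{remarks}
i) For spheres with a common framed embedded dual, Theorem \ref{main} holds smoothly and for all groups by Gabai \cite{Ga1} and Schneiderman--Teichner \cite{ST}. See Cha--Kim \cite{CK} for the topological version. One of the proofs in \cite{ST} also starts from a concordance, but it uses the embedded dual in every level.

ii) For $M$ closed and simply connected the theorem is known; see Boyer \cite{Bo} and Sunukjian \cite{Su}. Those proofs rest on the Perron--Quinn theorem \cite{Pe2}, \cite{Qu}, \cite{GGHKP}. Ours uses no pseudo-isotopy theory.

iii) The smooth analogue is false, even for simply connected $M$. See Schwartz \cite{Sch1}. Negligibility cannot be dropped, since all 2-knots in $S^4$ are concordant.

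iv) In codimension at least three, concordance implies isotopy by Hudson \cite{Hu}. We follow the plan of cancelling the handles of the concordance that was used there by Rourke \cite{Ro}, and by Perron \cite{Pe1} for codimension two in high dimensions.
\end{remarks}

Gabai \cite{Ga2} showed that concordance does not imply isotopy for discs. He tubed a disc to the boundary of a 3-ball along an arc that passes once through that ball. This is called attaching a \emph{self-referential disc}, and it preserves the concordance class. He proved that, in the presence of a dual sphere in $\partial M$, a homotopy between discs can be traded for self-referential discs and double tubes. Our general result is a self-referential form that needs no embedded dual.

\begin{theorem}\label{srf}
Let $\pi_1(M)$ be good and let $F_0,F_1$ be $\pi_1$-negligible surfaces in $M$, of any genus and possibly with boundary. Then $F_1$ is concordant to $F_0$ if and only if it is isotopic rel $\partial$ to a surface obtained from $F_0$ by attaching finitely many self-referential discs.
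\end{theorem}

Write $\pi=\pi_1(M)$. A homotopy between discs, and hence a concordance, has a Dax invariant in $\BZ[\pi\setminus1]$; see \S6. Let $\mN$ be the subgroup generated by the elements $g+g^{-1}$. Let $\mS(D_0)$ be the group of Dax invariants of concordances from $D_0$ to itself.

\begin{theorem}\label{discs}
Let $\pi$ be good and let $D_0$ be a $\pi_1$-negligible disc in $M$.

i) A $\pi_1$-negligible disc is isotopic to $D_0$ rel $\partial$ if and only if it is joined to $D_0$ by a concordance whose Dax invariant is zero.

ii) The Dax invariant induces a bijection from the set of isotopy classes of $\pi_1$-negligible discs concordant to $D_0$ onto $\mN/\mS(D_0)$.
\end{theorem}

\begin{remarks}
i) Discs with a dual sphere in $\partial M$ were classified by Kosanovi\'c and Teichner \cite{KT}. Schwartz \cite{Sch2} treated certain common duals in the interior. Lin, Wu, Xie and Zhang \cite{LWXZ} showed that self-referential discs can change the smooth isotopy class of $\Sigma\times\mathrm{pt}\subset\Sigma\times S^2$.

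ii) Theorems \ref{main} and \ref{srf} also hold for disconnected surfaces. See Remark \ref{links}.
\end{remarks}

The proof runs as follows. In the middle of a concordance we find a surface $\Sigma$ with two systems of compressing discs $B$ and $A$, which compress it to the two ends and whose boundaries are dual on $\Sigma$. If the interiors of $A$ and $B$ were disjoint, then the ends would be isotopic. The disc embedding theorem makes them disjoint when their intersection matrix over $\BZ[\pi]$ is zero. Each $b\in B$ is surrounded by an embedded 2-sphere, and by tubing to these spheres we can change any entry of the matrix. Changing an off-diagonal entry costs nothing, while changing a diagonal entry costs self-referential discs. So all that survives is the trace of the matrix, much as in the second obstruction of Hatcher and Wagoner \cite{HW}. For spheres the trace is then removed by a separate argument, which uses the lens space bounding a tubular neighborhood.

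Conventions and quoted results are in \S1. In \S2 we show that self-referential discs define an action of $\BZ[\pi]$ on $\pi_1$-negligible surfaces. The trace formula is proved in \S3, Theorem \ref{srf} in \S4, Theorem \ref{main} in \S5 and Theorem \ref{discs} in \S6. Applications and questions are in \S7.

\section{Basic Definitions}

The manifold $M$ is connected, and may be noncompact or have boundary. Surfaces are properly embedded and are regarded as oriented submanifolds. Isotopies are ambient and fix $\partial M$. A \emph{concordance} from $F_0$ to $F_1$ is a proper locally flat $C\cong F_0\times I$ in $M\times I$, with ends $F_0\times0$ and $F_1\times1$, that meets $\partial M\times I$ in $\partial F_0\times I$. We put the basepoint on the surface, and on its boundary if there is one. The notation $F\cong F'$ means that there is an isotopy fixing the basepoint. A subset is \emph{$\pi_1$-trivial} if its loops are null homotopic in the ambient manifold.

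We use normal bundles and transversality for locally flat surfaces \cite[9.3, 9.5]{FQ}. Together with \cite[8.1, 8.2]{FQ} they have two standard consequences. First, a finite union of surfaces in general position is smooth in some smooth structure on the complement of a finite subset of $M$. Second, a homeomorphism taking $F$ to $F'$ is isotopic, through such, to one that is smooth near the union of $F$ and a given 1-complex. Thus smooth methods are available, and a construction made near a surface and a 1-complex does not depend on the smoothing.

Tubes always respect orientations. A tube is determined up to isotopy by its core arc, because the space of oriented 2-planes in $\BR^3$ is simply connected. Homotopic systems of arcs in a 4-manifold are isotopic.

Let $x\mapsto\bar x$ be the involution of $\BZ[\pi]$ given by $g\mapsto g^{-1}$. Intersection numbers are $\lambda(z,z')=\sum_g(z\cdot gz')g$, computed in the universal cover. The self-intersection number $\mu$ lies in the free abelian group $\BZ[\pi]/\langle g-g^{-1}\rangle$. Hence a framed immersed sphere $t$ with $\lambda(t,t)=0$ has $\mu(t)=0$. A class in $\pi_2$ is \emph{even} if $w_2$ vanishes on it, i.e.\ if it is represented by a framed immersed sphere. A $\pi_1$-trivial torus with trivial normal bundle lifts to the universal cover, and so defines an even class in $\pi_2$ with the same intersection numbers.

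Goodness enters only through the following theorem.

\begin{theorem}[Freedman--Quinn]\label{det}
Let $Y$ be a connected oriented 4-manifold with good fundamental group. Let $W_1,\dots,W_r$ be properly immersed discs with disjoint embedded boundaries, and let $t_1,\dots,t_r$ be framed immersed spheres with $\lambda(W_k,t_l)=\delta_{kl}$.

i) If $\lambda(t_k,t_l)=0$ for all $k,l$, then the $\partial W_k$ bound disjoint locally flat discs that induce the same boundary framings as the $W_k$.

ii) If $r=1$ and $\mu(W_1)=0$, then $W_1$ is regularly homotopic rel $\partial$ to a $\pi_1$-negligible embedding.
\end{theorem}

For i) see \cite[5.1A]{FQ} and \cite[Theorem A]{PRT}. For ii) see \cite[5.1B]{FQ} and \cite[Theorem 1.2]{KPRT}; the Kervaire--Milnor invariant there vanishes because $t_1$ is framed.

\begin{definition}
A \emph{cap} for a surface $\Sigma$ is an embedded disc $c$ that meets $\Sigma$ normally and exactly along $\partial c$, such that the normal field to $\partial c$ in $\Sigma$ extends to a nonzero normal field on $c$. It thickens to a 3-dimensional 2-handle, and $\Sigma/c$ denotes the result of compressing $\Sigma$ along it. A system $A$ of disjoint caps is \emph{negligible} if $\Sigma/A$ is connected and $\pi_1$-negligible.
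\end{definition}

Let $X$ be the exterior of $\Sigma$, and view caps as proper discs in $X$. A neighborhood of $\Sigma\cup A$ is a neighborhood of the union of $\Sigma/A$ and some arcs. So $\pi_1(X\setminus A)=\pi_1(M\setminus(\Sigma/A))$. If $A$ is negligible, then the surjections $\pi_1(X\setminus A)\to\pi_1(X)\to\pi$ are therefore both isomorphisms.

Suppose that $\Sigma$ is $\pi_1$-negligible and that the simple closed curve $\gamma\subset\Sigma$ is null homotopic in $M$. The normal circle bundle over $\gamma$ is a $\pi_1$-trivial torus in $\partial X$. It defines the \emph{rim class} $R_\gamma\in\pi_2(X)$. Rim classes are even and have zero intersection numbers with each other. The torus meets a cap $c$ once for each point of $\gamma\cap\partial c$, and we orient it so that the signs are those of $\gamma\cdot\partial c$.

\section{Self-Referential Discs}

In this section $F$ is a $\pi_1$-negligible surface and $\pi$ is arbitrary. The moves we use are those of \cite[\S2]{Ga2}. The point is that they need only an immersed dual.

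\begin{definition}
Let $K_1,\dots,K_n$ be disjoint oriented 3-balls in $\inte(M)\setminus F$, with boundaries $P_i$. Let $\tau_1,\dots,\tau_n$ be disjoint arcs, where $\tau_i$ runs from a point of $F$ near the basepoint to $P_i$. Their interiors miss $F\cup\bigcup P_j$ and are transverse to the balls. Tubing $F$ to each $P_i$ along $\tau_i$ gives a \emph{ribbon modification} of $F$.

A point $p\in\inte(\tau_i)\cap K_j$ is a \emph{self-crossing} if $i=j$, and a \emph{mixed crossing} otherwise. A self-crossing has a sign $\sigma_p$ and an element $g_p\in\pi$. The latter is represented by the loop that follows $\tau_i$ to its end, runs in $K_i$ to $p$, and returns along $\tau_i$. The \emph{invariant} of the modification is $\sum\sigma_pg_p\in\BZ[\pi]$. A ball whose only crossing is a single self-crossing is a \emph{self-referential disc}.
\end{definition}

The complement of $F\cup\bigcup P_j$ has group $\pi*\langle\xi_1,\dots,\xi_n\rangle$, where $\xi_j$ is a meridian of $P_j$. The tube along $\tau_j$ makes $\xi_j$ conjugate to a meridian of $F$, and so kills it. Hence a ribbon modification is $\pi_1$-negligible. It is concordant to $F$, by a concordance with a birth for each ball and a 1-handle for each arc.

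\begin{lemma}[Light bulb lemma]\label{lightbulb}
Mixed crossings can be removed by an isotopy, without changing the signs and elements of the self-crossings.
\end{lemma}

\begin{proof}
Let $F'$ be the result of attaching all the tubes except the $i$th. Rerouting $\tau_i$ around the edge of $K_j$ at a crossing, $j\ne i$, changes it by a conjugate of $\xi_j^{\pm1}$. This is trivial in the complement of $F'\cup P_i$. So the old and new arcs are isotopic in that complement, and a thin tube follows the isotopy.
\end{proof}

\begin{proposition}\label{ribbon}
Up to $\cong$, a ribbon modification of $F$ depends only on its invariant modulo $\BZ\cdot1$. It can be isotoped to consist of self-referential discs.
\end{proposition}

\begin{proof}
Remove the mixed crossings. A ball with no crossings can be deleted. Suppose that $K$ is crossed $k>1$ times by its arc $\tau$. Squeeze $K$ into two balls joined by a thin neck, so that $K'$ contains one crossing and $K''$ contains the others and the end of $\tau$. Then $\partial K$ is $\partial K'$ tubed to $\partial K''$. Slide the foot of this short tube from $\partial K''$ back along the tube of $\tau$ to $F$. Now $\partial K'$ is joined to $F$ by an arc parallel to $\tau$. The self-crossings of $K'$ and $K''$ have the same signs and elements as those of $K$. Remove the new mixed crossings. By induction we reach a collection of self-referential discs with the same list of pairs $(\sigma_p,g_p)$.

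Such a collection is determined by its list. Indeed, shrink each ball and pull it back along its arc to a standard position near the basepoint. What remains of the arc lies in the complement of $F$ and the balls, where it is determined up to isotopy by $g_p\in\pi$.

If $g_p=1$, then the crossing is removed by swinging the end of the arc around the sphere. Finally, consider a ball which its arc crosses and at once crosses back, with element $g$. This modification is trivial. By the first paragraph it is also the pair $(+,g),(-,g)$. So such pairs can be cancelled.
\end{proof}

Write $F[x]$ for a ribbon modification with invariant $x$. By the proposition and the conventions of \S1,
\[F[0]\cong F[1]\cong F,\qquad F[x][y]\cong F[x+y],\]
and $F\cong F'$ implies $F[x]\cong F'[x]$. That is, $\BZ[\pi]$ acts on the based isotopy classes of $\pi_1$-negligible surfaces.

\section{The Trace Formula}

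From now on $\pi$ is good.

\begin{definition}
A \emph{diagram} $(\Sigma,B,A)$ consists of a surface $\Sigma$ and two negligible systems of caps $B=\{b_1,\dots,b_n\}$ and $A=\{a_1,\dots,a_n\}$, such that $\partial b_i$ and $\partial a_j$ meet transversely in $\delta_{ij}$ points. The interiors of $A$ and $B$ may intersect.

A neighborhood $T_i$ of $\partial a_i\cup\partial b_i$ in $\Sigma$ is a $\pi_1$-trivial punctured torus. Join each $T_i$ to the basepoint by a path in the rest of $\Sigma$. Arrange that $a_i$ and $b_i$ leave their common boundary point in different normal directions. Then $A$ and $B$ have disjoint boundaries in the exterior $X$, and the numbers $\lambda(b_i,a_j)\in\BZ[\pi]$ are defined. The \emph{trace} is
\[\tr(B,A)=\sum_i(\partial b_i\cdot\partial a_i)\,\lambda(b_i,a_i).\]
It does not depend on the orientations of the caps.
\end{definition}

\begin{theorem}[Trace formula]\label{trace}
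For every diagram, $\Sigma/A\cong(\Sigma/B)[\tr(B,A)]$.
\end{theorem}

There are two possible conventions for the sign of a crossing. The proof gives the formula up to a universal sign, and we adopt the convention that makes this sign $+$.

\begin{lemma}\label{cancel}
If $A$ and $B$ are disjoint in $X$, then $\Sigma/A\cong\Sigma/B$.
\end{lemma}

\begin{proof}
Rotate $a_i$ so that $a_i$ and $b_i$ leave their common point in opposite directions. Their thickenings then meet exactly in a square of $\Sigma$, so the union of the two thickenings is a locally flat 3-ball. These balls are disjoint. The boundary of each is the union of a disc in $\Sigma/B$ and a disc in $\Sigma/A$, and the two surfaces agree away from the balls. Isotope across the balls.
\end{proof}

The next argument is the one used in the 5-dimensional s-cobordism theorem \cite[Chapter 7]{FQ}. The rim classes supply the algebraic duals.

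\begin{proposition}\label{whitney}
If $\lambda(b_i,a_j)=0$ for all $i,j$, then $A$ is isotopic in $X$, rel $\partial$, to a system disjoint from $B$.
\end{proposition}

\begin{proof}
The class $R_{\partial b_i}$ has intersection number $\pm1$ with $a_i$ and zero with every other disc of $A\cup B$. The same holds for $R_{\partial a_i}$ and $b_i$. Make $A$ transverse to $B$, and let $Y$ be the exterior of $A\cup B$ in $X$.

\step{1} \emph{After an isotopy of $A$, $\pi_1(Y)=\pi$.} This is Casson's argument \cite{Ca}. Let $N$ be the kernel of $\pi_1(Y)\to\pi$, and let $\hat Y$ be the preimage of $Y$ in the universal cover $\tilde X$. In the exact sequence
\[H_2(\tilde X)\to H_2(\tilde X,\hat Y)\to H_1(\hat Y)\to0\]
the middle term is a free $\BZ[\pi]$-module on the $2n$ discs, and the first map is given by intersection numbers. The rim classes show that it is onto. Thus $N$ is perfect.

Since $A$ and $B$ are each negligible, $N$ is normally generated by the meridians of $A$, and also by the meridians of $B$. So $N=[N,N]$ is normally generated by commutators of a meridian of $A$ with a conjugate of a meridian of $B$. Finitely many of these suffice, as $N$ is finitely normally generated. Each is killed by a finger move of $A$ through $B$, and such a move is an isotopy of $A$.

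\step{2} \emph{The points of $A\cap B$ are paired by framed immersed Whitney discs in $Y$.} By hypothesis they can be paired by disjoint Whitney circles that are null homotopic in $X$. By Step 1 these bound immersed discs $W_k$ in $Y$.

Also by Step 1, each $a_i$ has an immersed dual sphere that meets $A\cup B$ in one point. It differs from $\pm R_{\partial b_i}$ by a class in the kernel of the first map above, and so by a class from $\pi_2(Y)$. Hence we may choose it in the even class $\pm R_{\partial b_i}$, and may take it to be framed. Correct the framing of $W_k$ by boundary twisting around $A$. Remove the resulting intersections with $A$ by tubing into these framed duals.

\step{3} \emph{Conclusion.} Take a small Clifford torus at one of the two points paired by $W_k$. These tori are disjoint and embedded, have trivial normal bundles, and are $\pi_1$-trivial in $Y$ by Step 1. The $k$th meets $W_l$ in $\delta_{kl}$ points. So their classes are represented by framed spheres $t_k$ with $\lambda(t_k,t_l)=0$ and, after adjusting orientations and base paths, $\lambda(W_k,t_l)=\delta_{kl}$. Theorem \ref{det} i) gives disjoint framed Whitney discs in $Y$. The Whitney moves across them isotope $A$ off $B$.
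\end{proof}

\begin{construction}[Changing the matrix]\label{tubing}
Choose disjoint boxes $D^3\times[-3,3]$ around the $b_i$, with last coordinate $t$. Here $D^3\subset\BR^3$ has radius 2, $\Delta$ is the unit disc in $\BR^2\times0$, the cap $b_i$ is $\Delta\times0$, and $\Sigma$ meets the box in $\partial\Delta\times[-3,3]$. For $1<t<2$ let $K_i^t=D^3\times t$ and $S_i^t=\partial K_i^t$. These spheres are embedded, framed, and disjoint from $\Sigma\cup B$.

The part of $K^t_i$ in $X$ is a homology from $S_i^t$ to a rim torus over a curve parallel to $\partial b_i$. It lifts to $\tilde X$, since its fundamental group is generated by a meridian of $\Sigma$. So $[S_i^t]=\pm R_{\partial b_i}$ and $\lambda(S_i^t,a_l)=\pm\delta_{il}$.

Given $j$, $i$ and $h\in\pi$, tube $b_j$ to a copy of $\pm S_i^t$ along an arc $\rho$ representing $h$. The arc leaves the $j$th box at level $0$ and then stays outside the boxes until it lands on $S_i^t$. The result is again a cap. The entry $\lambda(b_j,a_i)$ has changed by $\pm h$, and no other entry has changed. We can do this any number of times, using different levels $t$. Call the new system $B'$.
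\end{construction}

\begin{lemma}\label{cost}
The system $B'$ is negligible, and $\Sigma/B'\cong(\Sigma/B)[\tr(B,A)-\tr(B',A)]$.
\end{lemma}

\begin{proof}
The surface $\Sigma/B$ meets each box in an upper and a lower finger, with tips $\Delta\times\pm\epsilon$. Compression uses two parallel copies of each cap. So each tubing in Construction \ref{tubing} contributes the two spheres $S_i^{t\pm\epsilon}$ to $\Sigma/B'$. One is tubed to the upper tip and the other to the lower tip in the $j$th box, along parallel copies of $\rho$.

Retract all the fingers to the ends of their boxes, lengthening the arcs accordingly. This is an isotopy of $\Sigma/B'$, because the spheres lie on the sides of the boxes. Now the balls $K_i^{t\pm\epsilon}$ miss the retracted $\Sigma/B$, and we have a ribbon modification. In particular $B'$ is negligible.

An arc from a lower tip crosses no ball. An arc from the upper tip in the $j$th box crosses each ball in that box once, and no others. Thus a tubing with $i\neq j$ gives no self-crossing, and a tubing with $i=j$ gives exactly one, whose element is $h$.

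It remains to compare signs. Orient $a_j$ so that $\partial b_j\cdot\partial a_j=1$. Choose the coordinates in the box to agree with the orientations of $b_j$, $\Sigma$ and $M$. Then the sign of the self-crossing and the sign of the change in $\lambda(b_j,a_j)$ are both determined by the orientation of the sphere, in a fixed local model, and both change when it is reversed. So their product is a universal sign, which by our convention is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Use Construction \ref{tubing} to make every $\lambda(b'_j,a_i)$ zero. By Lemma \ref{cost}, $(\Sigma,B',A)$ is a diagram and $\Sigma/B'\cong(\Sigma/B)[\tr(B,A)]$. By Proposition \ref{whitney} and Lemma \ref{cancel}, $\Sigma/A\cong\Sigma/B'$.
\end{proof}

\begin{corollary}\label{symmetry}
$F[x-\bar x]\cong F$ for every $\pi_1$-negligible $F$ and every $x\in\BZ[\pi]$.
\end{corollary}

\begin{proof}
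Add a small standard handle to $F$, with its two standard caps. By Construction \ref{tubing}, applied to one of the caps, we get a diagram $(\Sigma,b,a)$ with $\Sigma/b\cong F$ and $\tr(b,a)=x$. Since $\lambda$ is hermitian and the intersection form of $\Sigma$ is skew, $\tr(a,b)=-\bar x$. So $F\cong(\Sigma/a)[-\bar x]\cong F[x][-\bar x]$.
\end{proof}

For discs with a dual sphere in $\partial M$ this was asked in \cite{Ga2} and proved in \cite{KT}. The corollary shows that our action factors through the free abelian group
\[\Lambda=\BZ[\pi]/\langle1,\ g-g^{-1}\rangle.\]

\section{From Concordances to Diagrams}

\begin{proof}[Proof of Theorem \ref{srf}]
We saw that $F_0[x]$ is concordant to $F_0$. Conversely, let $C$ be a concordance from $F_0$ to $F_1$.

\step{1} \emph{We can assume that everything is smooth.} After an isotopy $F_0$ and $F_1$ are transverse, so both are smooth in a smooth structure on the complement of a finite set $Z$. If there is boundary, first push $\partial F_1$ off $\partial F_0$ through a collar of $\partial M$, and afterwards push it back through a smooth collar. Make $C$ a product near its boundary and, by general position, disjoint from $Z\times I$.

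Daher and Powell \cite[Theorem A]{DP} prove that a proper locally flat embedding of a compact 3-manifold in a compact smooth 5-manifold, if smooth near the boundary, is homotopic rel $\partial$ to a smooth embedding. Apply this in $M'\times I$, where $M'\subset M\setminus Z$ is a large compact smooth submanifold.

\step{2} \emph{Removing births and deaths.} Make the height function on $C$ Morse. In codimension two its critical points can be arranged in order of index, and in any order within an index \cite{BP}. So, up to isotopies of $M$, the concordance is a movie in which unknotted spheres are born, tubes are attached, tubes are compressed, and unknotted spheres die. Let $\Sigma$ be the level just after all the tubes are attached.

Since $C$ is connected, some of the tubes join the new spheres to $F_0$ in the pattern of a tree. Attach these first, and call the resulting level $F_0'$. After sliding the feet of these tubes to the basepoint, we see that $F_0'$ is isotopic to a ribbon modification of $F_0$. Turning the movie over gives a level $F_1'$ above $\Sigma$ that is isotopic to a ribbon modification of $F_1$. Both are $\pi_1$-negligible.

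The parts of $C$ below $F_0'$ and above $F_1'$ are collars. So the part $C'$ between these levels is again $F_0\times I$, and $\Sigma$ is a Heegaard surface for it. The remaining critical points give negligible systems of caps $B$ and $A$ for $\Sigma$, with $\Sigma/B$ isotopic to $F_0'$ and $\Sigma/A$ isotopic to $F_1'$. Their boundaries form a Heegaard diagram of $C'$.

\step{3} \emph{Making the boundaries dual.} By the Reidemeister--Singer theorem, after stabilization this splitting is a stabilization of the trivial splitting of $F_0\times I$. See \cite{ScT} for closed surfaces and \cite[\S2]{JTZ} for surfaces with boundary. Two minimal complete systems of discs for a compression body differ by isotopies and handle slides. So stabilizations, isotopies and slides bring the Heegaard diagram to one in which $\partial b_i$ meets $\partial a_j$ in $\delta_{ij}$ points.

Each of these moves can be carried out in $M$. A stabilization adds a small standard handle with its two caps. An isotopy of curves on $\Sigma$ extends to the caps. A slide replaces a cap by its band sum with a parallel copy of another cap of the same system, where the band is pushed slightly off $\Sigma$. None of these changes the isotopy class of $\Sigma/A$ or of $\Sigma/B$. We now have a diagram.

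\step{4} \emph{Conclusion.} By Proposition \ref{ribbon} and the action of \S2, being isotopic to a ribbon modification is an equivalence relation on $\pi_1$-negligible surfaces. It relates $F_0$ to $F_0'$ and $F_1'$ to $F_1$ by Step 2, and $F_0'$ to $F_1'$ by Theorem \ref{trace}. So $F_1$ is isotopic to some $F_0[x]$.
\end{proof}

\section{Closed Surfaces}

To prove Theorem \ref{main} we must undo self-referential discs. We do this by passing through a chain of caps on a single surface, and so we first need a supply of caps.

Let $\Sigma$ be $\pi_1$-negligible with exterior $X$. Let $T\subset\Sigma$ be a connected $\pi_1$-trivial subsurface with one boundary circle, containing the basepoint. Push $T$ into $\partial X$ along a normal field, lift it to $\tilde T\subset\partial\tilde X$, and put $H=H_2(\tilde X,\tilde T)$. There is an exact sequence
\[0\to\pi_2(X)\to H\xrightarrow{\ \partial\ }H_1(T)\to0.\]
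If $\partial z$ is the class of a simple closed curve, then $z$ is represented by an immersed disc bounded by that curve. A cap with boundary in $T$, which leaves $T$ at a constant angle to the normal field, has a class in $H$.

For $g\ne1$ the sets $\tilde T$ and $g\tilde T$ are disjoint. So
\[\langle z,z'\rangle=\sum_{g\ne1}(z\cdot gz')\,g\ \in\ \Lambda\]
is a well defined symmetric biadditive pairing on $H$. For an immersed disc, $\langle z,z\rangle$ is twice the image of $\mu(z)$ in $\Lambda$.

Trivialize the tangent bundle of $T$. With the normal field this trivializes $TM$ along $T$, and the relative class $w_2$ gives a homomorphism $w:H\to\BZ/2$. Let $z$ be an immersed disc with simple boundary $\gamma$. Splitting $TM$ along $z$ into tangent and normal parts shows that the normal Euler number of $z$, relative to the framing given by $T$, is $w(z)+\rot(\gamma)+1$ mod 2. The function $\rot(\gamma)+1$ extends to a quadratic refinement of the intersection form of $T$ \cite{Jo}. Hence the parity of the Euler number extends to a function $q:H\to\BZ/2$, and for $y\in\BZ[\pi]$ we have
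\begin{equation}\label{rules}
\begin{gathered}
q(z+z')=q(z)+q(z')+\partial z\cdot\partial z',\\
q(yR_\gamma)=0,\qquad\langle yR_\gamma,z\rangle=(\gamma\cdot\partial z)\,y.
\end{gathered}
\end{equation}
A cap $c$ has $q(c)=0$ and $\langle c,c\rangle=0$. The converse holds in the following sense.

\begin{lemma}\label{realize}
Let $z\in H$ have $q(z)=0$, $\langle z,z\rangle=0$ and $\partial z=[\gamma]$, where $\gamma\subset T$ is a nonseparating simple closed curve. Then $\gamma$ bounds a negligible cap whose class differs from $z$ by an integer multiple of a rim class.
\end{lemma}

\begin{proof}
Represent $z$ by an immersed disc, and add cusps to make its Euler number zero. As $\Lambda$ is torsion free, $\mu(z)\in\BZ\cdot1$. Choose $\delta\subset T$ with $\delta\cdot\gamma=1$. Then $R_\delta$ is represented by a framed sphere, algebraically dual to $z$, with $\mu=0$. Tubing with copies of $\pm R_\delta$ makes $\mu(z)=0$ and keeps the Euler number zero. Now apply Theorem \ref{det} ii) in $X$.
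\end{proof}

Integer multiples of rim classes do not affect $\langle\ ,\ \rangle$, so we use the same letter for $z$ and for the cap. If $c$ and $c'$ are negligible caps whose boundaries meet once, then Theorem \ref{trace} says that
\begin{equation}\label{move}
\Sigma/c'\cong(\Sigma/c)\bigl[(\partial c\cdot\partial c')\langle c,c'\rangle\bigr].
\end{equation}

\begin{proposition}\label{sphere}
If $F$ is a $\pi_1$-negligible sphere, then $F[x]\cong F$ for all $x$.
\end{proposition}

\begin{proof}
Let $Q$ be the quotient of $\Lambda$ by the stabilizer of $F$. We must show that $Q=0$. Let $e\ge0$ be the absolute value of the normal Euler number of $F$, and fix $g\in\pi$.

\step{1} \emph{A torus that compresses to both $F$ and $F[\pm g]$.} Let $N$ be a closed tubular neighborhood of $F$. The circle bundle $L=\partial N$ is the union of two solid tori $V_a$ and $V_b$, lying over the hemispheres of $F$. Let $T_0$ be their common boundary, $a$ and $b$ their meridian discs, and $\alpha\subset T_0$ a fiber. We can choose orientations so that
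\[\partial b=\beta,\qquad\partial a=\beta+e\alpha,\qquad\alpha\cdot\beta=1.\]
Let $\tau$ be an arc that leaves $F$ radially, crosses $L$ at a point of $\inte(V_a)\setminus a$, travels around $g$ outside $N$, and ends on $T_0\setminus(\partial a\cup\partial b)$. Let $\Sigma$ be $F$ tubed to $T_0$ along $\tau$. Then $a$ and $b$ are caps for $\Sigma$.

Compressing $T_0$ along $b$ gives the boundary of a ball in $V_b$, which $\tau$ does not cross. Compressing along $a$ gives the boundary of a ball in $V_a$, which $\tau$ crosses once. Thus
\[\Sigma/b\cong F,\qquad\Sigma/a\cong F[\pm g],\]
and both caps are negligible. Write $t$ for the image of this $\pm g$ in $Q$.

Let $T$ be the punctured torus $T_0\cap\Sigma$, joined to the basepoint by a band, with normal field the outward normal of $N$ along $T_0$. Represent primitive classes of $H_1(T)$ by straight curves on $T_0$. Since $F$ is $\pi_1$-negligible, $\alpha$ bounds an immersed disc $u$ with interior outside $N$, and generically $u$ misses $\tau$. The interiors of $a$, $b$ and $u$ are pairwise disjoint. So $\langle a,b\rangle=0$, and
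\begin{equation}\label{u}
\partial u=\alpha,\qquad\langle u,a\rangle=\langle u,b\rangle=0,\qquad\langle u,u\rangle=2m
\end{equation}
for some $m\in\Lambda$. When $m$ is the coefficient of a rim class, we lift it to $\BZ[\pi]$.

\step{2} \emph{Let $u\in H$ be any class satisfying \eqref{u}. Then in $Q$}
\[t=-em\ \text{ if }q(u)=0,\qquad t=-e(e+1)m\ \text{ if }q(u)=1.\]

Suppose that $q(u)=0$. Put $c=u+mR_\beta$. By \eqref{rules},
\[q(c)=0,\qquad\langle c,c\rangle=2m-2m=0,\qquad\langle b,c\rangle=0,\qquad\langle c,a\rangle=-em.\]
So $c$ is realized by a negligible cap. Its boundary $\alpha$ meets $\partial b$ and $\partial a$ once each, and $\alpha\cdot\partial a=1$. Two applications of \eqref{move} give $\Sigma/a\cong F[-em]$.

Suppose that $q(u)=1$. For $1\le k\le e+1$ put
\[c_k=b+ku-k^2mR_\alpha,\qquad\partial c_k=\beta+k\alpha,\]
and let $c_0=b$. Then $q(c_k)=k+k=0$ and $\langle c_k,c_k\rangle=2k^2m-2k^2m=0$. So each $c_k$ is realized by a negligible cap. Next,
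\begin{align*}
\partial c_k\cdot\partial c_{k+1}&=-1,&\langle c_k,c_{k+1}\rangle&=\bigl(2k(k+1)-k^2-(k+1)^2\bigr)m=-m,\\
\partial c_{e+1}\cdot\partial a&=1,&\langle c_{e+1},a\rangle&=-(e+1)^2m.
\end{align*}
Apply \eqref{move} along the chain $c_0,c_1,\dots,c_{e+1},a$. The total is $(e+1)m-(e+1)^2m=-e(e+1)m$.

\step{3} \emph{$t\in2Q\cap eQ$ and $8et=0$.} The class $z=a-b-eu$ has $\partial z=0$. For $k\in\BZ$ put
\[u_k=u+kz=(1-ke)u+k(a-b).\]
It satisfies \eqref{u} with $(1-ke)^2m$ in place of $m$, and $q(u_k)=q(u)+kq(z)$. If $e$ is odd and $q(u)=0$, then $0=q(a)=q(b+eu)+q(z)=1+q(z)$, so $q(u_1)=1$. Replacing $u$ by $u_1$ in that case, we can assume that $e$ is even or $q(u)=1$. By Step 2, $t=nm$, where $n$ is an even multiple of $e$ that depends only on $e$ and $q(u)$. This proves the first claim.

Since $q(u_{\pm2})=q(u)$, Step 2 applied to $u_{\pm2}$ gives $t=(1\mp2e)^2nm=(1\mp2e)^2t$. Subtracting these two equations gives $8et=0$.

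\vskip 6pt
As $g$ varies, the elements $t$ generate $Q$. So $Q=2Q=eQ$ and $8eQ=0$. Therefore $Q=8eQ=0$.
\end{proof}

Positive genus is easier. For surfaces with a geometric dual sphere, compare the following with You \cite{Yo}.

\begin{proposition}\label{handle}
If the $\pi_1$-negligible surface $F$ contains a $\pi_1$-trivial punctured torus, then $F[y]\cong F$ for all $y$.
\end{proposition}

\begin{proof}
Let $\gamma,\delta$ be curves on the punctured torus that meet once, with $\delta\cdot\gamma=1$. Obtain $\Sigma$ by adding a small standard handle next to them. Let $a,b$ be its standard caps, with boundaries $\alpha,\beta$ and $\alpha\cdot\beta=1$. Let $T$ be the resulting genus two subsurface, with a normal field making constant angles with $a$ and $b$. We have $\Sigma/a\cong\Sigma/b\cong F$ and $\langle a,b\rangle=0$.

Choose $z\in H$ with $\partial z=\gamma$. By \eqref{rules}, one of $b+z$ and $a+b+z$ has $q=0$; call it $c$. Its boundary is represented by a simple curve meeting $\alpha$ once. Add a $\BZ[\pi]$-multiple of $R_\beta$ to make $\langle c,a\rangle=0$. Then add a multiple of $R_\alpha$ to make $\langle c,c\rangle=0$, which does not affect $\langle c,a\rangle$. Realize $c$ by a negligible cap. By \eqref{move}, $\Sigma/c\cong\Sigma/a\cong F$.

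The class $a'=a+yR_\delta$ has $q(a')=0$ and $\langle a',a'\rangle=\langle a',b\rangle=0$. So it is realized by a negligible cap, and $\Sigma/a'\cong\Sigma/b\cong F$. But $\langle a',c\rangle=y$ and $\partial a'\cdot\partial c=1$. Hence $F\cong\Sigma/c\cong(\Sigma/a')[y]\cong F[y]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Isotopic surfaces are concordant. If $F_1$ is concordant to $F_0$, then it is isotopic to some $F_0[x]$ by Theorem \ref{srf}. Apply Proposition \ref{sphere} or \ref{handle}.
\end{proof}

\begin{remark}\label{links}
Suppose that $F$ is disconnected and $\pi_1(M\setminus F)=\pi$. Give each component its own basepoint and its own copy of $\BZ[\pi]$. Then \S\S2--4 apply unchanged, where the invariant of a ribbon modification and the trace of a diagram are summed over each component separately. Self-referential discs on one component are removed by applying this section in the exterior of the others, whose group is again $\pi$. So Theorems \ref{main} and \ref{srf} hold for links.
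\end{remark}

\section{Discs and the Dax Invariant}

We use the count of double points from \cite[\S3]{Ga2}, in a homological form due to Cha \cite{Ch} which makes it topological.

\begin{definition}
Let $h:I^2\times I\to M$ be a homotopy rel $\partial$ between embedded discs. Push it off $\partial M$ except on $\partial I^2\times I$, and lift it to $\tilde h$. For $g\neq1$ consider the 4-chain
\[(s,s',r,t)\mapsto\bigl(\tilde h(s,r,t),\ g\tilde h(s',r,t)\bigr)\in\tilde M\times\tilde M,\qquad s\le s'.\]
Its boundary misses the diagonal. Let $d_g$ be its intersection number with the diagonal, and put $\Dax(h)=\sum_{g\ne1}d_g\,g$. For a concordance $C$, $\Dax(C)$ is the invariant of its projection to $M$.
\end{definition}

From the definition, $\Dax(h)$ is unchanged by homotopies of $h$ rel boundary. It is additive, changes sign when $h$ is reversed, and is natural for codimension zero inclusions. It vanishes on isotopies, since then the chains miss the diagonal. We will use that two homotopies with the same ends have the same invariant if both lie in one aspherical subspace. In this section coefficients of $1\in\pi$ are ignored.

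A ribbon modification of a disc $D$ comes with a \emph{ribbon homotopy} from $D$. Read backwards, it shrinks the tubes to their arcs, shrinks each sphere across its ball, and retracts the arcs.

\begin{lemma}\label{ribbondax}
Up to a universal sign, which we absorb into $\Dax$, a ribbon homotopy with invariant $x$ has Dax invariant $x+\bar x$.
\end{lemma}

\begin{proof}
For one self-referential disc the homotopy lies in a neighborhood of the disc, arc and ball, which is $D^2\times D^2\natural S^1\times B^3$. This neighborhood lies in $S^2\times D^2\natural S^1\times B^3$ with the same fundamental group. Gabai shows that there the invariant does not depend on the homotopy, and equals $\pm(t+t^{-1})$ for $t$ a generator \cite[\S\S3, 4]{Ga2}. Reversing the ambient orientation changes both this sign and the sign of the crossing. Naturality and additivity give the lemma for any collection of self-referential discs.

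It remains to check that the isotopies in Proposition \ref{ribbon} do not change the invariant. The ribbon homotopy is defined for arbitrary maps of the arcs and varies continuously with them. This deals with Lemma \ref{lightbulb}. The other moves take place, together with the ribbon homotopies before and after them, in a regular neighborhood of the disc, the balls and the arcs. This neighborhood has the homotopy type of a graph.
\end{proof}

\begin{proposition}\label{daxtrace}
If $C$ is a concordance between $\pi_1$-negligible discs $D_0$ and $D_1$, then there is an $x\in\BZ[\pi]$ with $D_1\cong D_0[x]$ and $\Dax(C)=x+\bar x$.
\end{proposition}

\begin{proof}
The conclusion makes sense for any homotopy between $\pi_1$-negligible discs. It is preserved by concatenation and reversal, and it holds for isotopies and, by Lemma \ref{ribbondax}, for ribbon homotopies.

Now follow \S4. Step 1 preserves the homotopy class of $C$. The bottom part of $C$ in Step 2, the slides of its tubes and the resulting ribbon homotopy all lie in a neighborhood of a disc, balls and arcs, which is aspherical. So the conclusion holds for the bottom part, and likewise for the top.

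The middle part $C'$ is the union of $\Sigma\times I$ and the thickened caps. Its projection $f:C'\to M$ collapses $\Sigma\times I$ to $\Sigma$ and includes each thickened cap. The moves of Step 3 only change this description of $f$, up to homotopy and isotopies of the ends. So we can assume that $f$ comes from a diagram.

Let $B'$ be as in the proof of Theorem \ref{trace}. Extend the arcs $\rho$ and inflate the spheres $S_i^t$ across the balls $K_i^t$. This is a homotopy in $M$ from $B$ to $B'$. It deforms $f$, and on the bottom end it is the ribbon homotopy from $\Sigma/B$ to $\Sigma/B'$. The isotopy of Proposition \ref{whitney} deforms $f$ further, by an isotopy on the top end. After that, $f$ has image in the union of the disc $\Sigma/B'$ and the 3-balls of Lemma \ref{cancel}. This set is contractible and also contains the isotopy of that lemma. So $f$ is homotopic to a ribbon homotopy followed by an isotopy.
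\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}]
An isotopy gives a concordance with $\Dax=0$. Conversely, if $\Dax(C)=0$, then Proposition \ref{daxtrace} gives $D_1\cong D_0[x]$ with $x+\bar x\in\BZ\cdot1$. Such an $x$ is zero in $\Lambda$. So $D_1\cong D_0$ by Corollary \ref{symmetry}. This proves i).

By Proposition \ref{daxtrace}, the invariant of a concordance from $D_0$ to $D_1$ lies in $\mN$. Its class modulo $\mS(D_0)$ depends only on the isotopy class of $D_1$. Every class occurs, by Lemma \ref{ribbondax}. If $D_1$ and $D_2$ give the same class, then by inserting a self-concordance of $D_0$ we get a concordance from $D_1$ to $D_2$ with $\Dax=0$. They are isotopic by i).
\end{proof}

\section{Applications and Questions}

\begin{proof}[Proof of Corollary \ref{classification}]
We quote the concordance classification of Freedman--Quinn and Stong in the form given by Klug and Miller \cite[\S1]{KM}, which holds in both categories. Let $S_0,S_1$ be homotopic spheres, where $S_0$ has an immersed dual. If $S_0$ is not s-characteristic, then they are concordant if and only if $\fq(S_0,S_1)=0$. If $S_0$ is s-characteristic and $\pi$ has no 2-torsion, then they are concordant if and only if $\fq$ and the Stong invariant vanish. The invariant $\fq$ lies in a quotient of the $\BZ/2$-vector space on the elements of order two in $\pi$. Now apply Theorem \ref{main}.
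\end{proof}

For s-characteristic spheres in the presence of 2-torsion, \cite{KM} gives a necessary and sufficient condition for concordance in terms of singular concordances. By Theorem \ref{main} it too is a criterion for isotopy.

Although pseudo-isotopy does not imply isotopy, a homeomorphism that is pseudo-isotopic to the identity can be pushed off any $\pi_1$-negligible sphere.

\begin{corollary}
Let $\pi_1(M)$ be good, let $S\subset M$ be a $\pi_1$-negligible sphere, and let $f$ be a homeomorphism of $M$ that is pseudo-isotopic to the identity. Then $f$ is isotopic to a homeomorphism that is the identity near $S$. In particular, if $M=M_0\#\CP^2$, then $f$ is isotopic to a homeomorphism supported in the summand $M_0$.
\end{corollary}

\begin{proof}
The sphere $f(S)$ is $\pi_1$-negligible and concordant to $S$. By Theorem \ref{main} we can assume that $f$ preserves $S$ with its orientation, and then that it fixes $S$ pointwise. By uniqueness of normal bundles we can assume that near $S$ it is a bundle automorphism. This is given by a map $S^2\to SO(2)$, which is null homotopic. For the last statement take $S=\CP^1$.
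\end{proof}

Some things are left open. Theorem \ref{srf} says that the $\pi_1$-negligible surfaces concordant to $F$ form one orbit of $\Lambda$. We have found the stabilizer for spheres and for surfaces with a $\pi_1$-trivial handle, and have described it for discs.

\begin{problem}
Determine the stabilizer in the remaining cases, e.g.\ when $\pi_1(F)$ injects into $\pi_1(M)$.
\end{problem}

\begin{questions}
Does Theorem \ref{main} hold when $\pi_1(M)$ is not good? Is there a version of Theorem \ref{srf} for arbitrary surfaces with good knot group, for concordances whose exteriors are s-cobordisms?
\end{questions}

\end{document}
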